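\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Holomorphic sectional curvature \& Lang's conjecture]{Holomorphic sectional curvature, Brody curves and Lang's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact complex manifold with a real-analytic K\"ahler metric of semi-negative holomorphic sectional curvature. We prove that every Brody curve in $X$ lies in a compact, flat, totally geodesic immersed complex torus, and that finitely many compact families of such tori suffice. Lang's conjectures on hyperbolicity and on the special set follow for $X$ and all of its subvarieties. We also answer a question of Y.~Zhang: in every dimension at least two there is a manifold of almost nonpositive holomorphic sectional curvature which has no K\"ahler metric of semi-negative holomorphic sectional curvature.
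\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A compact K\"ahler manifold of negative holomorphic sectional curvature is Kobayashi hyperbolic by the Schwarz lemma, and has ample canonical bundle by Wu-Yau \cite{WY} and Tosatti-Yang \cite{TY}. When the curvature is allowed to vanish, a good deal is known about the canonical bundle. It is nef in the semi-negative case \cite{TY} and ample in the quasi-negative case \cite{DT}; see Heier-Lu-Wong \cite{HLW} and Heier-Lu-Wong-Zheng \cite{HLWZ} for structure theorems. Y.~Zhang \cite{Zh} obtained nefness, the absence of rational curves and the Miyaoka-Yau inequality under a still weaker condition, almost nonpositive holomorphic sectional curvature.

Much less is known about what survives of hyperbolicity. A semi-negatively curved manifold may contain complex tori even when its canonical bundle is ample, as subvarieties of abelian varieties show. The Schwarz lemma excludes rational curves, but it does not say where the entire curves are.

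\subsection{Motivations}
Lang \cite{La} made two conjectures about a projective variety $Y$.
\begin{itemize}
\item[(I)] $Y$ is hyperbolic if and only if every map from a complex torus to $Y$ is constant, if and only if all subvarieties of $Y$ are of general type.
\item[(II)] If $Y$ is of general type, the images of the nonconstant maps from complex tori to $Y$ are not Zariski dense.
\end{itemize}
One direction of (I) has recently been settled. A hyperbolic compact K\"ahler manifold has ample canonical bundle \cite{OA}, and the subvarieties of a hyperbolic projective variety are of general type by Qin-Tian \cite{QT}. The other direction asks for a compact torus to be produced from a transcendental entire curve. This direction and (II) are open in general. For subvarieties of complex tori they are classical results of Bloch, Ochiai \cite{Oc}, Green \cite{Gr} and Kawamata \cite{Ka}, whose proofs use the ambient group. Since such submanifolds are the basic examples of semi-negative holomorphic sectional curvature, we ask whether the curvature condition is enough.

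\begin{ques}\label{ques}
If a compact K\"ahler manifold of semi-negative holomorphic sectional curvature is not hyperbolic, must it contain the image of a complex torus? Do these images form a closed analytic subset?
\end{ques}

We answer both questions affirmatively, in all dimensions, for real-analytic metrics.

\subsection{A closing theorem for Brody curves}
A \emph{Brody curve} is a nonconstant holomorphic map $\C\to X$ with bounded derivative. By \cite{Br}, a compact complex space is hyperbolic if and only if it contains no Brody curve. Put
\[
\F:=\{f'(0)\mid f:\C\to X\text{ is holomorphic with bounded derivative}\}\subset T_X.
\]

\begin{thm}\label{main}
Let $(X,\omega)$ be a compact K\"ahler manifold such that $\omega$ is real-analytic and has semi-negative holomorphic sectional curvature.
\begin{itemize}
\item[(1)] $\F$ is a closed complex analytic subset of $T_X$.
\item[(2)] There are finitely many flat compact complex tori $A_1,\ldots,A_m$ such that every Brody curve in $X$ is the image of a one-parameter subgroup of some $A_j$ under a totally geodesic holomorphic isometric immersion $A_j\to X$.
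\end{itemize}
In particular, the analytic Zariski closure of a Brody curve is the image of a complex torus.
\end{thm}

The proof shows that the tangent spaces of these immersed tori form finitely many compact analytic subsets of the Grassmann bundles of $T_X$.

\begin{rem}
Theorem \ref{main} applies to every K\"ahler-Einstein metric of semi-negative holomorphic sectional curvature, since such metrics are real-analytic. It makes no assumption on the fundamental group or on the bisectional curvature. Its closest Riemannian counterpart is the theorem of Bangert-Schroeder \cite{BS}: a compact real-analytic manifold of nonpositive sectional curvature that contains a $k$-flat contains a closed $k$-flat. Their argument uses convexity of the distance function, which is not available here, and their closed flat need not be complex. Wu-Zheng \cite{WZ} treated real-analytic K\"ahler metrics of nonpositive bisectional curvature whose flat directions foliate an open set; see Liu \cite{Li} for smooth metrics. In our setting the Brody curves may fill only a thin subset of $X$, which is not known in advance to be complex.
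\end{rem}

\subsection{Lang's conjectures}
For a closed analytic subset $Y\subset X$, let $\Sp(Y)$ be the union of the images of all nonconstant holomorphic maps from compact complex tori to $Y$. No closure is taken in this definition.

\begin{thm}\label{lang}
Let $(X,\omega)$ be as in Theorem \ref{main} and let $Y\subset X$ be a closed analytic subset.
\begin{itemize}
\item[(1)] $\Sp(Y)$ is a closed analytic subset, and it is the union of the Brody curves in $Y$.
\item[(2)] If $Y$ is irreducible and of general type, then $\Sp(Y)\ne Y$.
\item[(3)] The following are equivalent: {\rm(a)} $Y$ is hyperbolic; {\rm(b)} $\Sp(Y)=\emptyset$; {\rm(c)} every positive-dimensional irreducible closed analytic subset of $Y$ is of general type.
\end{itemize}
\end{thm}

The implication (a)$\Rightarrow$(c) is \cite[Theorem B]{QT}. The new content of (3) is that (b) and (c) each imply (a).

\begin{rem}
Items (1) and (2) give the Green-Griffiths-Lang conjecture for Brody curves in $Y$. We do not prove it for arbitrary entire curves, and we do not know whether Theorems \ref{main} and \ref{lang} hold for metrics that are only smooth.
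\end{rem}

The main new tool is a Liouville theorem for deformations of Brody curves. If $J$ is the variation field of a real one-parameter family of Brody curves, the curvature hypothesis forces $u=|J|^2$ to satisfy
\[
u\,u_{z\bar zz\bar z}\ge2|u_{zz}|^2\quad\text{on }\C.
\]
Exponentials satisfy this inequality with the constant $1$. With the constant $2$ it leads to a blow-up at finite radius unless $u$ is a quadratic polynomial. This takes the place of convexity, and shows that Brody curves diverge at most linearly.

\subsection{Almost nonpositive holomorphic sectional curvature}
For a K\"ahler class $\alpha$, Zhang \cite{Zh} defined $\mu_\alpha$ as the infimum, over K\"ahler metrics in $\alpha$, of the maximum of the holomorphic sectional curvature. A manifold with a class satisfying $\mu_\alpha=0$ is of almost nonpositive holomorphic sectional curvature in his sense. He asked in \cite[Section 7]{Zh} for an almost nonpositive manifold that carries no semi-negative K\"ahler metric.

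\begin{thm}\label{example}
For every $n\ge2$ there is an $n$-dimensional projective manifold with ample canonical bundle which has a K\"ahler class $\alpha$ with $\mu_\alpha=0$, but has no smooth K\"ahler metric of semi-negative holomorphic sectional curvature in any class.
\end{thm}

\subsection{Organization}
Section \ref{pre} collects elementary facts on curvature and on real-analytic sets. The Liouville theorem is proved in Section \ref{jacobi}. The two parts of Theorem \ref{main} are proved in Sections \ref{analytic} and \ref{closing}, and Theorem \ref{lang} in Section \ref{seclang}. Section \ref{remarks} contains the examples of Theorem \ref{example}.

\section{Preliminaries}\label{pre}

Until the end of Section \ref{seclang}, $(X,\omega)$ is as in Theorem \ref{main}. We identify real tangent vectors with their $(1,0)$-parts, and write $H(v)=R(v,\bar v,v,\bar v)\le0$ without dividing by $|v|^4$. For a holomorphic curve $f(z)$ and a holomorphic section $J$ of $f^*T_X$ we have
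\begin{equation}\label{bochner}
\partial_z\partial_{\bar z}|J|^2=|\nabla_zJ|^2-R(f',\overline{f'},J,\bar J).
\end{equation}
In particular,
\begin{equation}\label{subh}
\partial_z\partial_{\bar z}|f'|^2=|\nabla_zf'|^2-H(f')\ge|\nabla_zf'|^2.
\end{equation}

\begin{lem}\label{flat}
\begin{itemize}
\item[(1)] If a germ of holomorphic curve has constant $|f'|$, then $\nabla_zf'=0$, $H(f')=0$ and $f(z)=\exp(zf'(0))$. This applies to every Brody curve.
\item[(2)] $v\in\F$ if and only if $\ell_v(z):=\exp(zv)$ is holomorphic near $0$. Thus $\F$ is a cone, and is the zero set of a real-analytic function on $T_X$.
\item[(3)] If a complex subspace $V\subset T_xX$ lies in $\F$, then $\exp|_V$ is a totally geodesic holomorphic isometric immersion.
\end{itemize}
\end{lem}

\begin{proof}
Item (1) follows from \eqref{subh}, because a bounded subharmonic function on $\C$ is constant. If $\ell_v$ is holomorphic near $0$, it is holomorphic on $\C$ by analyticity, and $|\ell_v'|=|v|$ since it maps rays to geodesics. So $\F$ is the zero set of $v\mapsto\int_{|z|\le1}|\bar\partial\ell_v|^2$, which proves (2).

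In (3), the map $\exp|_V$ is real-analytic and is holomorphic on each line through $0$. Its Taylor series shows that it is holomorphic. Expand a local potential of the pullback of $\omega$ as $\sum\varphi_{pq}$, with $\varphi_{pq}$ of bidegree $(p,q)$. Lines through $0$ are mapped isometrically, so $\sum pq\,\varphi_{pq}(w)=|w|^2$. Hence the pullback is the flat metric. Now apply (1) to all affine lines in $V$.
\end{proof}

The next lemma is the usual computation at a maximum of $H$, which goes back to Berger, carried to third order.

\begin{lem}\label{point}
Suppose $H(v)=0$, and define $\Theta_v$ by $\langle\Theta_va,b\rangle=-R(v,\bar v,a,\bar b)$. Then $\Theta_v\ge0$. If $a,b\in\ker\Theta_v$, then $R(a,\bar b)v$ is orthogonal to $\ker\Theta_v$.
\end{lem}

\begin{proof}
For $\lambda\in\C$ we have
\begin{align*}
0\ge H(v+\lambda w)={}&4\re\big(\lambda R(w,\bar v,v,\bar v)\big)+4|\lambda|^2R(v,\bar v,w,\bar w)+2\re\big(\lambda^2R(w,\bar v,w,\bar v)\big)\\
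&+4|\lambda|^2\re\big(\lambda R(w,\bar v,w,\bar w)\big)+|\lambda|^4H(w).
\end{align*}
The linear term vanishes and the quadratic part is nonpositive. Averaging over $\arg\lambda$ gives $\Theta_v\ge0$. If $w\in\ker\Theta_v$, the quadratic part has mean zero, so it vanishes, and then so does the cubic term. Polarizing $R(w,\bar v,w,\bar w)=0$ on $\ker\Theta_v$ and conjugating gives the last claim.
\end{proof}

Let $Z$ be the zero set of a real-analytic function. Its regular locus, the set of points where $Z$ is a real-analytic submanifold, is open, dense and subanalytic. Its intersection with a relatively compact subanalytic open set has finitely many components, each of finite volume; see \cite{BM}. We also use Kurdyka's theorem \cite{Ku}: a bounded subanalytic set is a finite union of pieces, in each of which two points can be joined by an arc of length at most a constant times their Euclidean distance. Consequently:
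\begin{itemize}
\item[(K)] Every sequence in a relatively compact connected subanalytic submanifold has a subsequence which is Cauchy for the inner distance.
\end{itemize}
The following argument is due to Diederich-Forn\ae ss \cite{DF}.

\begin{lem}\label{segre}
If $Z$ lies in a complex manifold and its regular locus is a complex submanifold, then $Z$ is complex analytic.
\end{lem}

\begin{proof}
In a small coordinate ball $U$ write $Z=\{\rho(z,\bar z)=0\}$, where $\rho(z,\bar w)$ converges on $U\times U$ and $\rho(z,\bar z)$ is real. Let $Y_0$ be one of the finitely many components of the regular locus in $U$. Then $\rho(z,\bar w)=0$ for all $z,w\in Y_0$. Put
\[
Y_1=\{z\in U\mid\rho(z,\bar w)=0\ \ \forall w\in Y_0\},\qquad Y_2=\{z\in Y_1\mid\rho(z,\bar w)=0\ \ \forall w\in Y_1\}.
\]
The set $Y_2$ is closed and complex analytic in $U$, and $Y_0\subset Y_2\subset Z$. By density, $Z\cap U$ is the union of these finitely many sets $Y_2$.
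\end{proof}

\section{Jacobi fields along Brody curves}\label{jacobi}

Let $S$ be the set of nonzero regular points of $\F$. For $z\in\C$ let $\phi_z(v)$ be the parallel translate of $v$ along $\exp(tzv)$, $0\le t\le1$. This is a real-analytic diffeomorphism of $T_X$ that preserves lengths. On $\F$ it is given by $\phi_z(v)=\ell_v'(z)$, so it preserves $\F$ and $S$.

The connection splits the tangent space of $T_X$ at $v\in T_xX$ complex linearly as $T_xX\oplus T_xX$, with the horizontal part written first. Given $\zeta\in T_vS$, choose a real-analytic arc $v_s$ in $S$ with initial velocity $\zeta$, and put
\[
F(z,s)=\exp(zv_s),\qquad J=J_\zeta=\partial_sF|_{s=0}.
\]
Then $J$ is a holomorphic section of $\ell_v^*T_X$, and $d\phi_z(\zeta)=(J(z),\nabla_zJ(z))$. Along $\ell_v$ we write $\Theta$ for $\Theta_{\ell_v'}$.

We begin with a blow-up lemma of Keller-Osserman type.

\begin{lem}\label{ode}
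There is no smooth function $U$ on $[0,\infty)$ such that, with $y=t^2U''$,
\[
U>0,\qquad y>0,\qquad Uy''\ge2y^2/t^2\qquad\text{for all }t>0.
\]
\end{lem}

\begin{proof}
Suppose that $U$ exists, and put $r=y/U$. Then
\[
(U^2r')'=Uy''-yU''\ge U^2r^2/t^2.
\]
Since $U^2r'=y'U-yU'$ vanishes at $t=0$, we get $r'>0$. Use dots for derivatives in $\tau=\log t$, and put $\lambda=\dot U/U$. We obtain
\[
\ddot r+(2\lambda-1)\dot r\ge r^2,\qquad\dot\lambda=r+\lambda-\lambda^2.
\]
The function $\lambda$ decreases whenever $\lambda>1+\sqrt r$, and $r$ is positive and increasing. Hence $2\lambda-1\le C\sqrt r$ for $\tau\ge0$. The positive function $p=\dot r\,r^{-3/2}$ therefore satisfies
\[
\dot p\ge\sqrt r\,\big(1-Cp-\tfrac32p^2\big),
\]
so $p\ge c>0$ for $\tau\ge0$. Then $r^{-1/2}$ has derivative at most $-c/2$ on $[0,\infty)$, which is impossible.
\end{proof}

\begin{prop}\label{liouville}
For $\zeta\in T_vS$ we have $\nabla_z\nabla_zJ=0$. Moreover $|J|^2=a+2\re(bz)+Q(\zeta)|z|^2$ for constants $a,b$, where
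\[
Q(\zeta)=|\nabla_zJ|^2+\langle\Theta J,J\rangle
\]
is independent of $z$.
\end{prop}

\begin{proof}
The map $F$ extends holomorphically to a neighborhood of $\C\times\{0\}$ in $\C^2$. Put $G=\nabla_zF_z$ and $J''=\nabla_z\nabla_zJ$. The connection is torsion-free and its curvature has type $(1,1)$, so $\nabla_sG=J''$ at $s=0$. Since $G=0$ for real $s$, we also have $\nabla_{\bar s}G=-J''$ there. Hence
\[
|G|^2=|s-\bar s|^2|J''|^2+O(|s|^3).
\]
By \eqref{subh}, the function $\partial_z\partial_{\bar z}|F_z|^2-|G|^2$ is nonnegative, and it vanishes at $s=0$. Its Laplacian in $s$ is therefore nonnegative at $s=0$. As $F^*\omega$ is closed, $\partial_s\partial_{\bar s}|F_z|^2=\partial_z\partial_{\bar z}|F_s|^2$. For $u=|J|^2$ this gives
\begin{equation}\label{fourth}
u_{z\bar zz\bar z}\ge2|J''|^2,\qquad u_{zz}=\langle J'',J\rangle,
\end{equation}
where the second formula holds because $J$ is holomorphic.

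Let $U(t)$ be the mean of $u$ on the circle $|z|^2=t$, and let $y=t^2U''$. The means of $z^2u_{zz}$ and $u_{z\bar zz\bar z}$ on this circle are $y$ and $y''$, as one checks on monomials. If $E(t)$ is the mean of $|J''|^2$, then \eqref{fourth} and the Cauchy-Schwarz inequality give
\[
y''\ge2E,\qquad y^2\le t^2EU.
\]
Suppose $J''\not\equiv0$. By analyticity $E$ has isolated zeros. Since $y(0)=y'(0)=0$, it follows that $y>0$, and hence $U>0$, for $t>0$. This contradicts Lemma \ref{ode}.

Thus $J''=0$ and $u_{zz}=0$. Being real, $u$ has the stated form, and \eqref{bochner} identifies its coefficient of $|z|^2$.
\end{proof}

Compactness of $X$ now allows us to remove the curvature term from $Q$. Put
\[
P_v:=\{a\in T_xX\mid(a,0)\in T_vS\}.
\]
At this stage $P_v$ is only a real subspace.

\begin{prop}\label{affine}
For $\zeta\in T_vS$ we have $J=J_0+zB$, where $J_0$ and $B$ are parallel along $\ell_v$. Moreover $\C B(0)\subset P_v$. In particular, both components of $\zeta$ lie in $\ker\Theta_v$.
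\end{prop}

\begin{proof}
Give $S$ the Riemannian metric $|J_\zeta(0)|^2+Q(\zeta)$. By Lemma \ref{point}, on $\{|v|<1\}$ it is uniformly equivalent to the metric induced from $T_X$. So, for each $d$, the $d$-dimensional part $S_d$ of $S\cap\{|v|<1\}$ has finite volume. The pullback of this metric by $\phi_z$ is
\[
N_z(\zeta)=|J_\zeta(z)|^2+Q(\zeta).
\]
By Proposition \ref{liouville}, $D(z,v)=\det N_z/\det N_0$ is a polynomial in $z,\bar z$. Since $\phi_z$ is a diffeomorphism of $S_d$, the integral of $D(z,\cdot)^{1/2}$ over $S_d$ does not depend on $z$. Let $z\to\infty$ along a ray. By Fatou's lemma, for almost every $v$ the polynomial $D(\cdot,v)$ does not tend to infinity on that ray, so it is constant there. By continuity $D\equiv1$.

Fix $v$. For $\eta\in\ker Q$ the field $J_\eta$ is parallel, so $N_z|_{\ker Q}$ does not depend on $z$. The quotient form of $N_z$ on $T_vS/\ker Q$ thus has constant determinant. It dominates the positive definite form $Q$, so it is bounded in $z$. This means that for each $\zeta$ the distance from $J_\zeta(z)$ to the real subspace $\{J_\eta(z)\mid\eta\in\ker Q\}$ is bounded on $\C$.

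The fields $J_\eta$, $\eta\in\ker Q$, span over $\C$ a subbundle $\mathcal E\subset\ell_v^*T_X$ with a parallel frame. Write $J=J^{\mathcal E}+J^\perp$; both terms are holomorphic. The function $|J^\perp|^2$ is bounded, and it is subharmonic by \eqref{bochner} and Lemma \ref{point}. So it is constant, and $J^\perp$ is parallel. Since $\nabla_z\nabla_zJ=0$, the term $J^{\mathcal E}$ is affine in $z$ in a parallel frame. Hence $J=J_0+zB$. The bound on the distance forces $\C B(0)\subset P_v$. Finally, parallel fields are annihilated by the curvature, so they lie in $\ker\Theta$.
\end{proof}

\section{$\F$ is complex analytic}\label{analytic}

Let $\pi:G_k\to X$ be the Grassmann bundle of complex $k$-planes in $T_X$, and let $\V\subset\pi^*T_X$ be the tautological bundle. The set
\[
\F_k:=\{V\in G_k\mid V\subset\F\}
\]
is the zero set of a real-analytic function. We call a submanifold of $G_k$ \emph{horizontal} if the connection of $\pi^*T_X$ preserves $\V$ along it. The projection $\pi$ is an immersion on such a submanifold.

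Let $V_v\subset T_xX$ be the space of vertical components of vectors in $T_vS$. It contains $v$, because $\F$ is a cone. Let $S^\circ\subset S$ be the dense open set on which $\dim V_v$ is locally constant.

\begin{prop}\label{local}
Let $v\in S^\circ$. Then $V=V_v$ is a complex subspace, it is the largest complex subspace of $\F$ containing $v$, and $T_vS=P_v\oplus V$. If $k=\dim_\C V$, then near $V$ the set $\F_k$ is a horizontal real-analytic submanifold $\Sigma_0$ with $\pi_*T_V\Sigma_0=P_v$. The bundle $\V$ is flat along $\Sigma_0$, and every point of $\Sigma_0$ is a maximal complex subspace of $\F$.
\end{prop}

\begin{proof}
Let $\mathbf v$ be the tautological section of the pullback of $T_X$ to $S^\circ$. The vertical component of $\zeta$ is $\nabla_\zeta\mathbf v$, so $\mathcal P=\ker\nabla\mathbf v$ is a distribution with fibers $(P_v,0)$. By Proposition \ref{affine} and Lemma \ref{point}, for all vector fields $\eta,\zeta$ on $S^\circ$,
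\begin{equation}\label{orth}
\nabla_\zeta\mathbf v\in\ker\Theta,\qquad R(\eta,\zeta)\mathbf v\perp\ker\Theta.
\end{equation}
If $\eta,\zeta$ are sections of $\mathcal P$, then $\nabla_{[\eta,\zeta]}\mathbf v=-R(\eta,\zeta)\mathbf v$, and this vanishes by \eqref{orth}. So $\mathcal P$ is integrable. Let $L$ be a small piece of the leaf through $v$. It is immersed in $X$, with tangent spaces $P\subset\ker\Theta$, and we give it the induced metric.

Any vector in $T_vS$ extends to a local vector field $\zeta$ with $[\zeta,\mathcal P]\subset\mathcal P$. For $B=\nabla_\zeta\mathbf v$ and $\eta$ tangent to $L$ we get
\begin{equation}\label{Bpar}
\nabla_\eta B=R(\eta,\zeta)\mathbf v\perp\ker\Theta.
\end{equation}
By Proposition \ref{affine}, every linear combination of such fields $B$ with constant complex coefficients is tangent to $L$. By \eqref{Bpar}, it is parallel for the induced metric. If $B'$ is such a combination, the commuting fields $B'$ and $\sqrt{-1}B'$ generate a germ of holomorphic curve of constant speed. By Lemma \ref{flat}, $B'\in\F$. So the complex span of $V_v$ lies in $\F$.

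Conversely, if $v\in V'\subset\F$ for a complex subspace $V'$, then $(0,V')\subset T_vS$, and so $V'\subset V_v$. This proves the first sentence of the proposition. It also shows that $V_w=V_v$ for $w\in V_v$ close to $v$.

For small $\epsilon$, the section $\mathbf v+\epsilon B$ maps $L$ into $S^\circ$. Its covariant derivative $\epsilon\nabla_\eta B$ therefore lies in $V_v\subset\ker\Theta_v$, and it vanishes by \eqref{Bpar}. The same holds at each point of $L$. Thus the fields $B$ are parallel in $\pi^*T_X$ and span the spaces $V_w$, $w\in L$.

It follows that $w\mapsto V_w$ has constant rank near $v$, and that its image is a horizontal submanifold $\Sigma_0\cong L$ along which $\V$ is flat. If $V'\in\F_k$ is close to $V$, it contains a vector $w$ close to $v$, and then $V'=V_w$. So $\Sigma_0$ is open in $\F_k$, and its points are maximal.
\end{proof}

Let $\Sigma$ be the component of the regular locus of $\F_k$ that contains $\Sigma_0$, with the metric induced from $X$. By analytic continuation, $\Sigma$ is horizontal and $\V$ is flat along it.

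For $V\in G_k$ and $w\in V$, let $\tau_wV$ be the parallel translate of $V$ along $\exp(tw)$, $0\le t\le1$. Translating $w$ as well gives a real-analytic diffeomorphism of the total space of $\V$. By Lemma \ref{flat}(3), it preserves $\V|_{\F_k}$, and hence also its regular locus. So for $V\in\Sigma$ the whole \emph{leaf} $\{\tau_wV\mid w\in V\}$ lies in $\Sigma$. We conclude that $\V$ is a parallel subbundle of $T\Sigma$. On the universal cover of $\Sigma$, its parallel sections are complete parallel vector fields, and their flows are isometries.

\begin{prop}\label{complex}
For every $V\in\Sigma$, the space $\pi_*T_V\Sigma$ is complex.
\end{prop}

\begin{proof}
We first show that the leaf through $V$ is relatively compact in $\Sigma$. Choose $r>0$ such that the exponential map $\Exp$ of $\Sigma$ is defined on the ball of radius $2r$ in $T_V\Sigma$. Using the isometric flows, the same holds at every point of the leaf. So the closed balls of radius $r$ about these points are compact. Since $\Sigma$ is horizontal, its metric is the restriction of a smooth metric on $G_k$, and (K) applies. Every sequence in the leaf has a Cauchy subsequence. This subsequence eventually lies in one of the compact balls, so it converges in $\Sigma$.

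Let $\zeta\in T_V\Sigma$. For $w\in V$, let $w(s)$ be the parallel translate of $w$ along the geodesic $\Exp(s\zeta)$, and put $F(w,s)=\exp(w(s))$ for small real $s$. This map is holomorphic in $w$ by Lemma \ref{flat}(3). Using the flows again,
\[
F(w,s)=\pi\big(\Exp(s\zeta_w)\big),
\]
where $\zeta_w$ is a tangent vector at $\tau_wV$ of length $|\zeta|$.

The vectors $\zeta_w$ lie in a compact subset of $T\Sigma$. So there is $\epsilon>0$, independent of $w$, such that $F(w,\cdot)$ extends holomorphically to the disc $|s|<\epsilon$, with values in a small ball about $F(w,0)$. Its Taylor coefficients in $s$ are holomorphic in $w$. Thus $F$ is holomorphic on $V\times\{|s|<\epsilon\}$, and its derivative in $w$ is bounded by Cauchy's estimates.

For small complex $s$, the tangent space $V_s$ of $F(\cdot,s)$ at $w=0$ therefore belongs to $\F_k$. The holomorphic curve $s\mapsto V_s$ passes through $V$, so it lies in $\Sigma$. Its projection to $X$ has derivative $\pi_*\zeta$ at $s=0$. Hence $\sqrt{-1}\,\pi_*\zeta\in\pi_*T_V\Sigma$.
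\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By Propositions \ref{local} and \ref{complex}, $T_vS=P_v\oplus V_v$ is complex for $v\in S^\circ$. Near a point that is not in the closure of $S^\circ$, the set $\F$ coincides with the zero section. By continuity, the regular locus of $\F$ is a complex submanifold. Lemma \ref{segre} completes the proof.
\end{proof}

\section{Closing the flat leaves}\label{closing}

By Theorem \ref{main}(1), each $\F_k$ is a compact complex analytic set. The projectivization of $\F$ is compact, so $\F$ has finitely many irreducible components. Consider one that is not the zero section. Choose $v\in S^\circ$ on it, and let $k$, $\Sigma_0$ and $\Sigma$ be as in Section \ref{analytic}. Then $W=\overline\Sigma$ is an irreducible component of $\F_k$. The union of the spaces $V\in W$ is an irreducible analytic subset of $\F$ that contains a neighborhood of $v$ in $\F$, so it is the given component. Theorem \ref{main}(2) is therefore a consequence of the following statement.

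\begin{prop}\label{torus}
There is a flat compact complex torus $A$ such that, for every $V\in W$, the map $\exp|_V$ factors through a quotient of $V$ isomorphic to $A$.
\end{prop}

Let $N\to W$ be the normalization. Let $M\to N$ be the canonical resolution \cite{Wl}; it commutes with local biholomorphisms, and local flows on $N$ lift to it. Then $M$ is a compact K\"ahler manifold. We keep the notation $\pi$, $\omega$, $\V$ for the pullbacks. Write $E(k)=\C^k\rtimes U(k)$.

\begin{lem}\label{split}
The universal cover of $N$ splits holomorphically and isometrically as $\widetilde N=\C^k\times B$, with the factor $\C^k$ tangent to $\V$. The deck group $\Gamma$ is a discrete subgroup of $E(k)\times\mathcal I$, where $\mathcal I$ is the group of holomorphic isometries of $B$. The group $\mathcal I$ is a Lie group acting properly on $B$.
\end{lem}

\begin{proof}
Let $\sigma$ be the orthogonal projection of $d\pi$ to $\V$. On $\Sigma$ it is a parallel $\V$-valued $(1,0)$-form. By continuity, $\V$ is unitary flat on $M$, and $\sigma$ is closed and holomorphic there.

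The connection and $\sigma$ are pulled back from $G_k$, so they are trivial along the fibers of $M\to N$. These fibers are connected and are deformation retracts of neighborhoods. Hence parallel frames of $\V$ and primitives of $\sigma$ exist near each fiber, and they descend to $N$ by normality. We obtain a parallel unitary frame of $\V$ on $\widetilde N$, and a holomorphic primitive $h:\widetilde N\to\C^k$ of $\sigma$.

The map $(V,w)\mapsto\tau_wV$ from $\V|_W$ to $W$ is continuous and surjective, and it is holomorphic over $\Sigma$. It therefore lifts to a holomorphic map $\V|_N\to N$. This gives a holomorphic action of $\C^k$ on $\widetilde N$ for which $h$ is equivariant. So $\widetilde N=\C^k\times B$, with $B=h^{-1}(0)$ a connected normal space. The form $\omega$ splits because $\V$ is parallel, and deck transformations respect the splitting.

The inner distance defined by $\omega$ induces the topology of $B$, because $N\to G_k$ is finite and $\Sigma$ is horizontal. By the van Dantzig-van der Waerden theorem, $\mathcal I$ is locally compact and acts properly. It acts effectively and smoothly on the regular locus of $B$, so it is a Lie group \cite{BoM}.
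\end{proof}

Let $\mathbf H$ be the identity component of the closure of $\C^k\Gamma$ in $E(k)\times\mathcal I$, and let $\Gamma_1=\Gamma\cap\mathbf H$. The next lemma is a Bieberbach-type argument in the style of Auslander; compare Kourganoff \cite{Kg}.

\begin{lem}\label{abelian}
$\mathbf H=\C^k\times G$ for a connected abelian subgroup $G\subset\mathcal I$, and $\mathbf H/\Gamma_1$ is compact.
\end{lem}

\begin{proof}
The closure of $\C^k\Gamma$ acts properly on $\widetilde N$, and $\Gamma$ acts cocompactly. So $\mathbf H/\Gamma_1$ is compact. Write $\mathbf H=\C^k\rtimes H'$ with $H'\subset U(k)\times\mathcal I$. The image of $\Gamma_1$ is dense in the connected group $H'$.

By Zassenhaus' lemma \cite[Theorem 8.16]{Ra}, there is a neighborhood $\{|w|<\epsilon\}\times\Omega$ of the identity in $\mathbf H$ whose intersection with any discrete subgroup lies in a connected nilpotent subgroup. Dilations of $\C^k$ are automorphisms of $\mathbf H$. Applying one, we see that any finite subset of $\Gamma_1\cap(\C^k\times\Omega)$ generates a nilpotent group of class at most $\dim\mathbf H$. By density, this intersection generates $\Gamma_1$. So $\Gamma_1$ is nilpotent.

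Its image in $E(k)$ is nilpotent and acts cocompactly on $\C^k$. Such a group of Euclidean isometries consists of translations. Indeed, the set of minimal displacement of a central element is an invariant affine subspace, hence the whole space. So the center consists of translations, whose directions are fixed by all linear parts. One divides by their real span and argues by induction on the dimension.

Thus $H'=:G$ lies in $\mathcal I$, and $\mathbf H=\C^k\times G$. The commutator subgroup of $\Gamma_1$ is a discrete subgroup of $\{0\}\times G$. By density it contains all commutators of $G$. Since $G$ is connected, it is abelian.
\end{proof}

It remains to prove that $G$ is trivial. The invariant transverse measure used below comes from an argument of Demailly \cite{De}, which was applied to foliations by Loray-Pereira-Touzet \cite{LPT}.

\begin{proof}[Proof of Proposition \ref{torus}]
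Let $\xi_1,\ldots,\xi_q$ be a basis of the Lie algebra $\mathfrak g$ of $G$, viewed as holomorphic vector fields on $B$.

\textbf{Claim:} the $\xi_j$ are linearly independent over $\C$ at a general point.

The isotropy groups of $G$ are compact, so only countably many isotropy algebras occur. By Baire's theorem there is $b\in B$ with trivial isotropy algebra such that $\C^k\times\{b\}$ contains a point lying over some $V\in\Sigma_0$. Suppose that $\xi'(b)=\sqrt{-1}\,\xi(b)$ with $\xi,\xi'\in\mathfrak g$. Since $G$ is abelian and acts by holomorphic isometries, the map
\[
\C^k\times\C\to X,\qquad(w,x+\sqrt{-1}y)\mapsto\pi\big(w,e^{x\xi+y\xi'}b\big)
\]
is holomorphic with bounded derivative. So all of its tangent spaces lie in $\F$. As $V$ is maximal and $\xi$ is orthogonal to $V$, we get $\xi(b)=\xi'(b)=0$. Hence $\xi=\xi'=0$, which proves the Claim.

The group $\Gamma$ acts by conjugation on the compact torus $\mathbf H/\Gamma_1$, and acts unitarily on $\C^k$. So it acts on $\mathfrak g$ with determinant $\pm1$. Put $p=k+q$. The polyvector
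\[
s=\partial_{w_1}\wedge\cdots\wedge\partial_{w_k}\wedge\xi_1\wedge\cdots\wedge\xi_q
\]
is then invariant under $\Gamma$ up to factors of modulus one. The vector fields lift to the resolution. Hence $s$ is a nonzero holomorphic section of $\Lambda^pT_M$ twisted by a unitary flat line bundle, and $|s|^2:=|\pi_*s|^2$ is a smooth function on $M$.

By Lemma \ref{flat}(1), $X$ has no rational curves. Since $M\to X$ is an immersion on a dense open set, $M$ is not uniruled. By Ou's theorem \cite{Ou} (see \cite{BDPP} for the projective case), $K_M$ is pseudoeffective. Choose a singular metric on $K_M$ with plurisubharmonic local weights $\varphi$. Let $r=\dim M-p$, and let $\theta$ be the contraction of $s$ with the coordinate holomorphic volume form. Then
\[
\Lambda=(\sqrt{-1})^{r^2}e^\varphi\,\theta\wedge\bar\theta
\]
is a globally defined positive $(r,r)$-form with bounded coefficients. For smooth $\varphi$, setting $\theta'=\partial\theta+\partial\varphi\wedge\theta$, one has
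\[
\ddb\Lambda=\ddb\varphi\wedge\Lambda+(\sqrt{-1})^{(r+1)^2}e^\varphi\,\theta'\wedge\overline{\theta'}\ge0.
\]
By local regularization, $\ddb\Lambda$ is a positive current in general. Its mass against a power of a K\"ahler form on $M$ is zero by Stokes' theorem. So $\ddb\Lambda=0$, and
\begin{equation}\label{stokes}
\int_M\ddb|s|^2\wedge\omega^{p-1}\wedge\Lambda=0.
\end{equation}

Consider the dense open set where $s\ne0$ and $\pi$ is an immersion; its complement has measure zero. There the commuting fields $\partial_{w_i},\xi_j$ span a holomorphic foliation. Almost everywhere, the integrand of \eqref{stokes} is a positive multiple of the leafwise Laplacian $\Delta|s|^2$. On a leaf, $s$ trivializes the anticanonical bundle, so
\[
\Delta|s|^2\ge|s|^2\Delta\log|s|^2=-|s|^2\,\mathrm{Scal},
\]
where $\mathrm{Scal}$ is the scalar curvature of the leaf. The leaves are immersed in $X$, so they have semi-negative holomorphic sectional curvature. By Berger's averaging formula, $\mathrm{Scal}\le0$, with equality only where the curvature tensor of the leaf vanishes. Now \eqref{stokes} shows that the leaves are flat.

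Lines in flat coordinates on a leaf have constant speed. By Lemma \ref{flat}, the $p$-dimensional tangent spaces of the leaves lie in $\F$. They contain $\V$, which is maximal over $\Sigma_0$. Therefore $q=0$.

Thus $\mathbf H=\C^k$ and $\Gamma_1$ is a lattice in it. Put $A=\C^k/\Gamma_1$. The map $\widetilde N\to X$ factors through $A\times B$, and every $\exp|_V$, $V\in W$, is its restriction to some $\C^k\times\{b\}$.
\end{proof}

This finishes the proof of Theorem \ref{main}(2). The last assertion of Theorem \ref{main} follows because the analytic Zariski closure of a one-parameter subgroup of a complex torus is a complex subtorus.

\section{Lang's conjectures}\label{seclang}

\begin{proof}[Proof of Theorem \ref{lang}]
(1) Every point in the image of a nonconstant map from a torus to $Y$ lies on a Brody curve in $Y$. Conversely, the Zariski closure of a Brody curve in $Y$ is the image of a torus and lies in $Y$. So $\Sp(Y)$ is the union of the Brody curves in $Y$.

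Let $N_1,\ldots,N_m$ be the spaces of Section \ref{closing}, one for each component of $\F$ other than the zero section. By the proof of Lemma \ref{split}, $\exp$ is holomorphic on $\V|_{N_j}$. Hence
\[
C_j=\{w\in\V|_{N_j}\mid\exp(zw)\in Y\text{ for all }z\in\C\}
\]
is an analytic cone. The set $\Sp(Y)$ is the union of the images in $X$ of the compact spaces $\mathbb P(C_j)$. It is analytic by Remmert's theorem.

(2) Suppose $\Sp(Y)=Y$, and let $d=\dim Y$. Some component of some $C_j$, not contained in the zero section, maps onto $Y$. At a general point $w$ of this component the projection is a submersion onto the smooth locus of $Y$. Choose a $(d-1)$-dimensional polydisc $t\mapsto w_t$ through $w$ whose projection is a hypersurface of $Y$ transverse to the vector $w$. Then $(z,t)\mapsto\exp(zw_t)$ is a holomorphic map $\C\times\mathbb D^{d-1}\to Y$ of generic rank $d$. By Kobayashi-Ochiai \cite{KO}, no such map exists when $Y$ is of general type.

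(3) By (1) and Brody's theorem, (a) and (b) are equivalent. If (b) fails, the image $Y'\subset Y$ of some torus satisfies $\Sp(Y')=Y'$. By (2) it is not of general type, so (c) fails. Finally, \cite[Theorem B]{QT} states that a positive-dimensional irreducible compact space in Fujiki's class $\mathcal C$ with a generically finite map to a compact hyperbolic space is of general type. This gives (a)$\Rightarrow$(c).
\end{proof}

\section{Remarks on almost nonpositive holomorphic sectional curvature}\label{remarks}

The rigidity in Lemma \ref{flat}(1) holds for smooth metrics, but it does not survive when the upper bound for the curvature only tends to zero. We use this to prove Theorem \ref{example}. The obstruction is a borderline case of Demailly's obstruction by cuspidal curves \cite[\S8]{De97}. The curvature estimate for a sum of metrics is a form of an inequality of Grauert-Reckziegel and H.~Wu \cite{Wu}.

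\begin{proof}[Proof of Theorem \ref{example}]
Let $A=E\times A'$, where $E$ is an elliptic curve and $A'$ is an abelian variety of dimension $n-1$. Let $L_1,L_2$ be very ample line bundles on $E,A'$, and put $L=L_1^3\boxtimes L_2$. Fix $\sigma\in H^0(E,L_1^2)$ with simple zeros. Let $\theta$ be general among the sections of $L^2$ whose restriction to $E\times\{0\}$ is a multiple of $\sigma^3$; we normalize the restriction to be $\sigma^3$. The base points of this linear system are the zeros of $\sigma$ on $E\times\{0\}$. At these points $\theta$ has nonzero derivative along $A'$, so its divisor is smooth by Bertini's theorem. Let
\[
\pi:X=\{w^2=\theta\}\to A
\]
be the associated double cover, contained in the total space of $L$. Then $X$ is smooth and $K_X=\pi^*L$ is ample. Let $\omega_A\in c_1(L)$ be the flat metric, and put $\alpha=\pi^*[\omega_A]$.

\emph{Step 1: $\mu_\alpha\le0$.} The kernel of $d\pi$ is a line at each point of $\{w=0\}$, transverse to this divisor, and is zero elsewhere. Start with a K\"ahler metric in $\alpha$ and add
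\[
C\ddb\big(\chi(|w|^2/\delta^2)\,|w|^4\big),
\]
where $\chi$ is a cutoff function equal to $1$ near $0$. This form has size $O(C\delta^2)$. Along $\{w=0\}$ it changes $H(v)$ by $-4C|dw(v)|^4$. Taking $C$ large and then $\delta$ small, we get a K\"ahler metric $\beta\in\alpha$ with $H_\beta(v)<0$ for all nonzero $v\in\ker d\pi$.

Put $\omega_\epsilon=\pi^*\omega_A+\epsilon\beta$. Given $v$, choose a germ $f$ with $f'(0)=v$ and $\nabla_zf'(0)=0$ for the connection of $\omega_\epsilon$. The identity in \eqref{subh} gives, at $z=0$,
\[
-H_{\omega_\epsilon}(v)=\partial_z\partial_{\bar z}|(\pi\circ f)'|^2+\epsilon\,\partial_z\partial_{\bar z}|f'|_\beta^2\ge-\epsilon H_\beta(v).
\]
On the compact set of $\beta$-unit vectors with $H_\beta(v)\ge0$ we have $|d\pi(v)|\ge c>0$. Therefore $H_{\omega_\epsilon}(v)\le C'\epsilon|v|^4_{\omega_\epsilon}$ for all $v$. Since $\omega_\epsilon/(1+\epsilon)\in\alpha$, we get $\mu_\alpha\le0$.

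\emph{Step 2: there is no semi-negative metric.} Suppose that $X$ has a smooth K\"ahler metric with $H\le0$. The curve $\pi^{-1}(E\times\{0\})=\{w^2=\sigma^3\}$ is irreducible and has cusps over the zeros of $\sigma$. On its smooth part, the flat coordinate $x$ of $E$ is a local parameter, defined up to translation. Let $f$ be the inclusion of this smooth part in $X$.

The function $|df/dx|^2$ is subharmonic by \eqref{subh}. It is bounded, since $dw/dx=O(|x|^{1/2})$ near a cusp placed at $x=0$. The smooth part is a compact Riemann surface with finitely many points removed, so this function is constant. By \eqref{subh} again, a real segment in $x$ ending at $0$ lifts to a geodesic of $X$. A geodesic is smooth up to its endpoint. But along this lift $w$ is $x^{3/2}$ times a nonvanishing holomorphic function, which is a contradiction.

Step 2 also excludes $\mu_\alpha<0$. Hence $\mu_\alpha=0$.
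\end{proof}

\end{document}
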